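\documentclass[11pt,reqno]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cost}{\mathsf{C}}
\newcommand{\lb}{\bar\ell}

\begin{document}

\title{Fluctuations of the minimax matching cost on the\\ two-dimensional flat torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu$ be the uniform measure on $\T^2$ and $\mu_n$ the empirical measure of $n$ independent points with law $\mu$. Leighton and Shor showed that the minimax matching cost $W_\infty(\mu_n,\mu)$ has order $n^{-1/2}(\log n)^{3/4}$. We determine the order of its fluctuations:
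\[
\Var W_\infty(\mu_n,\mu)\asymp\frac1{n\sqrt{\log n}} .
\]
Thus the longest edge is much longer than the spacing between points, but is determined to a precision much finer than this spacing. The normalized cost is tight. Its subsequential limits are nondegenerate, with a right tail bounded by $C\exp(-cx^{3/2})$ and a doubly exponential bound on the left tail, so they are neither Gaussian nor Gumbel. The proof computes the effect of multiplying $n$ by a constant twice, once at the largest scale and once at an intermediate scale.
\end{abstract}

\tableofcontents

\section{Introduction}

The cost of optimally matching a sample to its own law is a basic object of geometric probability and a natural goodness-of-fit statistic. Its typical size is known in considerable detail. In dimensions two and higher, its fluctuations have begun to be understood only recently. For the quadratic cost on the flat torus, Feng and Mordant \cite{FM26} found the variance and the limit law in dimensions two, three and four, and Feng \cite{Fen26} treated the higher dimensions. In the plane, the answer comes from approximating the centered cost by a quadratic form in the empirical process.

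This paper concerns the other end of the range of exponents: the planar minimax problem, in which the cost is the length of the longest edge. Here no such approximation is available. The cost is a maximum over a large class of random regions, and all length scales contribute to it. Its order was found by Leighton and Shor \cite{LS89}, and the existence of a leading constant, on the square, was proved this year \cite{COPW26}. To our knowledge it was not known whether the fluctuations are bounded in units of the spacing between points. We show that they tend to zero in these units, and we find the exact rate.

Let $\mu$ be Haar probability measure on $\T^2=(\R/\Z)^2$, let $X_1,\dots,X_n$ be independent with law $\mu$, and let $\mu_n=n^{-1}\sum_i\delta_{X_i}$. Set
\[
W_\infty(\mu_n,\mu)=\inf_{\pi\in\Pi(\mu_n,\mu)}\ \sup_{(x,y)\in\operatorname{supp}\pi}d_{\T^2}(x,y),
\qquad R_n=\sqrt n\,W_\infty(\mu_n,\mu),
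\]
where $\Pi(\mu_n,\mu)$ is the set of couplings.

\subsection{Main results}

\begin{theorem}\label{thm:var}
There are constants $0<c<C<\infty$ such that, for all sufficiently large $n$,
\[
\frac{c}{n\sqrt{\log n}}\le\Var W_\infty(\mu_n,\mu)\le\frac{C}{n\sqrt{\log n}} .
\]
\end{theorem}

\begin{theorem}\label{thm:tails}
Let $m_n$ be a median of $R_n$, and let $Y_n=(\log n)^{1/4}(R_n-m_n)$. There are $c,C>0$ such that, for all sufficiently large $n$ and all $x\ge0$,
\begin{align}
\P(Y_n>x)&\le C\exp(-cx^{3/2})+(\log n)^{-10},\label{eq:right}\\
\P(Y_n<-x)&\le C\exp(-ce^{cx})+(\log n)^{-10}.\label{eq:left}
\end{align}
Moreover, for every fixed $x$,
\begin{equation}\label{eq:nondeg}
\liminf_{n\to\infty}\P(Y_n>x)>0 .
\end{equation}
In particular $(Y_n)$ is tight, and every subsequential limit is nondegenerate and is neither Gaussian nor Gumbel.
\end{theorem}

The ratio of standard deviation to mean is therefore of order $1/\log n$. We do not prove that the subsequential limit is unique, and we do not treat the square or the two-sample problem.

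\subsection{Intuition and structure of proof}

Dilate the torus to side $L=\sqrt n$, so that the sample has intensity one. By Hall's theorem, $R_n>r$ exactly when some region contains more points than the area of its $r$-neighborhood. Roughly, the excess of points in the region must be larger than $r$ times its perimeter. So $r$ acts as a line tension.

The boundary of the region can lower its cost by bending. At tension $\tau$, bending a segment of length $\ell$ by an angle $\varphi$ costs about $\tau\varphi^2\ell$. It sweeps an area $\varphi\ell^2$, and so captures an excess of order $\sqrt\varphi\,\ell$. The best angle is $\varphi\approx\tau^{-2/3}$. Hence the effective tension should obey
\[
\tau_{2\ell}-\tau_\ell\approx-\tau_\ell^{-1/3},\qquad\tau_1\approx r .
\]
It is exhausted after about $r^{4/3}$ doublings, which explains why $R_n\asymp(\log n)^{3/4}$. One more doubling corresponds to a change of order $r^{-1/3}\asymp(\log n)^{-1/4}$ in $r$. If the scale at which the tension runs out is determined up to a constant factor, this must be the order of the fluctuations.

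We do not follow this recursion through all scales with the required precision. The proof has three steps.
\begin{enumerate}
\item For each $r$ there is a deterministic critical length $\ell_c$. The event $R_n>r$ is unlikely if $L\ll\ell_c$ and likely if $L\gg\ell_c$, with bounds that depend only on $L/\ell_c$ (Proposition~\ref{prop:critical}).
\item Multiplying $n$ by a large constant $K^2$ shifts $R_n$ by an amount of order $(\log n)^{-1/4}\log K$ (Proposition~\ref{prop:compare}). We couple two samples so that their large-scale fluctuations agree, and copy a boundary from one to the other. The extra scales are then inserted at an intermediate length where the tension is still of order $r$. A pigeonhole argument selects a length at which the copying error is only $O((\log n)^{-1/4})$.
\item Comparing the two descriptions gives Theorem~\ref{thm:tails}.
\end{enumerate}

\subsection{Related work}

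The order of the planar minimax cost is due to Leighton and Shor \cite{LS89}. Shor and Yukich \cite{SY91} treated higher dimensions, and Talagrand \cite{Tal21} gives a proof by chaining. The same exponent governs the correlation length of the planar random field Ising model, as shown by Ding and Wirth \cite{DW23}.

The closest earlier work is a series of papers on leading-order asymptotics. Otto, Palmieri and Wagner \cite{OPW25} and Otto and Palmieri \cite{OP26} studied curves in a Brownian potential, which form the linearized version of the problem. Cheng, Otto and Palmieri \cite{COP26} deduced the asymptotics of an isoperimetric problem with a white-noise volume term. Cheng, Otto, Palmieri and Wachtel \cite{COPW26} then proved that the mean minimax cost on the square, suitably normalized, converges. The picture of a tension that decreases from scale to scale underlies these works. The use of Hall's theorem together with a strong Gaussian approximation also appears in \cite{COPW26}, with errors that are small compared with $R_n$ but large compared with the fluctuations found here. For finite exponents, leading constants were obtained in \cite{AST19,AGGT26}.

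Bounding fluctuations by the increment of the typical value under a change of scale is an idea of Dekking and Host \cite{DH91}, used for the Gaussian free field in \cite{BDZ11}. Our third step is a form of it. Density estimates of the kind used in Appendix~\ref{app:reg} are known for minimizers of Minkowski-type perimeters \cite{CDNV18}. The counting argument in Lemma~\ref{lem:track} is the usual one for greedy lattice animals \cite{CGGK93}.

\subsection{Organization of the work and notation}

Section~\ref{sec:arcs} defines the cost of a piece of boundary and collects its basic properties. Sections~\ref{sec:critical} and~\ref{sec:compare} carry out the first two steps, and Section~\ref{sec:proofs} proves the theorems. Appendix~\ref{app:tools} states the published results that we use, labelled (A1)--(A6). Appendix~\ref{app:reg} proves the regularity of extremal regions.

\paragraph{Notation.}
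We work either on $\T_L=(\R/L\Z)^2$ with $L=\sqrt n$ and $\nu=\sum_i\delta_{LX_i}$, or in the plane with $\nu$ a Poisson process of intensity one. In both cases $\lambda$ is Lebesgue measure, $\xi=\nu-\lambda$, and $\xi(h)=\int h\dd\xi$. The closed disc of radius $r$ about $z$ is $B_r(z)$, and $\Sigma^r$ is the closed $r$-neighborhood of $\Sigma$. The length of a polygon $\Gamma$ is $|\Gamma|$. A dyadic number is a power of two. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, are absolute unless a dependence is shown.

\section{Hall's functional and the cost of an arc}\label{sec:arcs}

\subsection{Duality and concatenation}

For a bounded Borel function $h$, compactly supported in the planar case, put
\[
\Phi_r(h)=\int\sup_{B_r(z)}h\dd z-\int h\dd\nu .
\]
On the torus, $\Phi_r$ is unchanged by adding a constant to $h$. If $R_n\le r$, integrating against an optimal coupling shows that $\Phi_r(h)\ge0$ for all $h$. If $R_n>r$, the Hall--Strassen theorem gives a set $S$ of atoms with $\Phi_r(\1_S)<0$.

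We need a version of $\Phi_r$ for a boundary with two endpoints. For a function $\omega(z,w)$ of two points that vanishes on the diagonal, let
\[
S_r(\omega)=\int\sup_{w\in B_r(z)}\omega(z,w)\dd z .
\]
This functional is nonnegative and subadditive. With $dh(z,w)=h(w)-h(z)$, we have $\Phi_r(h)=S_r(dh)-\xi(h)$.

Let $\vartheta_{xy}(z,w)$ be the signed number of crossings of the segment from $z$ to $w$ with the oriented segment $[x,y]$, counted positively from right to left. Degenerate positions are resolved by averaging over infinitesimal translations of $[x,y]$. If $\Gamma$ is a closed oriented polygon in the plane, the sum of $\vartheta$ over its edges equals $dh_\Gamma$, where $h_\Gamma$ is its winding number. The same holds for a null-homologous system of closed polygons on the torus, with $h_\Gamma$ defined up to a constant. For an open polygon, $h_\Gamma$ is the winding number after closing it by its chord.

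\begin{definition}
An \emph{arc} from $x$ to $y$ is a bounded, compactly supported Borel function $u$. Its \emph{cost} is
\[
\cost(x,y;u)=S_r(\vartheta_{xy}+du)-\xi(u).
\]
\end{definition}

One should think of $u$ as the signed region between a curve and its chord. The straight arc $u=0$ costs at most $r|x-y|+\pi r^2$. Arcs can be concatenated: if $\Gamma$ has vertices $y_0,\dots,y_q$, subadditivity gives
\begin{equation}\label{eq:concat}
\cost\Bigl(y_0,y_q;\,h_\Gamma+\sum_iu_i\Bigr)\le\sum_i\cost(y_{i-1},y_i;u_i)-\xi(h_\Gamma).
\end{equation}
For a closed polygon or system, the same holds with $\Phi_r(h_\Gamma+\sum_iu_i)$ on the left.

For $w>0$, let $T_w(x,y)$ be the infimum of $\cost(x,y;u)$ over all $u$ with $|u|\le1$ that vanish outside the open rectangle with axis $[x,y]$ and half-width $w$.

\subsection{Choosing between two routes}

In this subsection $\nu$ is Poisson and $r\ge1$ is arbitrary. An \emph{$(\ell,\tau,v)$-link} is a family of random variables $Q(x,y)$, indexed by the pairs with $|x-y|=\ell$, with the following properties:
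\begin{itemize}
\item $Q(x,y)$ depends only on the points in $B_{2\ell}(x)$;
\item it is at least the infimum of the costs of arcs from $x$ to $y$ supported in that disc;
\item $\E Q(x,y)\le\tau\ell$ and $\Var Q(x,y)\le v\ell^2$.
\end{itemize}
We call $\ell$ the length and $\tau$ the tension. Joining $q\ge2$ links in a straight line gives a $(q\ell,\tau,Cv/q)$-link.

\begin{lemma}\label{lem:routes}
Let $\tau\ge0$, let $m\ge2$ be an integer, and let $\ell^{-2}\le\varphi\le1/10$. An $(\ell,\tau,v)$-link gives an $(\ell',\tau',v')$-link with
\[
\ell'=2m\ell(1+\cos\varphi),\qquad
\tau'=\tau+C\varphi^2\tau-c\sqrt\varphi+C\sqrt{v/m},\qquad
v'=C(\varphi+v/m).
\]
\end{lemma}

\begin{proof}
Consider two routes $\Gamma_\pm$, each made of $4m$ steps of length $\ell$. There are $m$ steps along the chord, then $m$ at angle $\pm\varphi$, then $m$ at angle $\mp\varphi$, and finally $m$ along the chord. Let $Q_\pm$ be the sum of the link variables along $\Gamma_\pm$, minus $\xi(h_{\Gamma_\pm})$. By \eqref{eq:concat} we may take $Q'=\min(Q_+,Q_-)$.

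By finite range of dependence, the sum of the link variables along a route has variance $O(mv\ell^2)$. The two winding numbers differ on a rhombus of area $\asymp m^2\ell^2\varphi$. Hence
\[
\E|Q_+-Q_-|\ge cm\ell\sqrt\varphi-C\ell\sqrt{mv}.
\]
Now use $2Q'=Q_++Q_--|Q_+-Q_-|$ and $\Var Q'\le\Var Q_++\Var Q_-$.
\end{proof}

\begin{lemma}\label{lem:iterate}
Suppose there is an $(\ell,\tau,1)$-link with $\ell\ge1$ and $\tau\ge0$. Put $\ell^+=\ell\exp(C(1+\tau)^{4/3})$. For every $s\ge C(1+\tau)\ell$ there is a link of length at most $s$, with $v=1$ and tension at most $C(1+\log_+(\ell^+/s))^{3/4}$.
\end{lemma}

\begin{proof}
Define $\tau_i$ by $(1+\tau_i)^{4/3}=(1+\tau)^{4/3}-c'i$, stopping when this quantity is at most $2$. Put $\varphi_i=a(1+\tau_i)^{-2/3}$. Choose a large constant $C'$, then $a$ small, then $m$ large, then $c'$ small. Lemma~\ref{lem:routes} then turns a link with tension $\tau_i$ and $v=C'\varphi_i\le1$ into one with tension $\tau_{i+1}$ and $v=C'\varphi_{i+1}$. The length is multiplied by a factor between $3m$ and $4m$.

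The induction starts after joining $C(1+\tau)$ of the given links in a line, and it stops at a length at most $\ell^+$. Take the last link whose length is at most $s$. At most $1+\log_+(\ell^+/s)$ steps remain after it, which gives the bound on its tension.
\end{proof}

\begin{lemma}\label{lem:loop}
Suppose there is a link of length at most $s/100$, with tension $\tau\ge0$ and $v=1$, where $s$ is large in terms of $\tau$. Then there is an event of probability at least $p(\tau)>0$, determined by the points in a given square of side $s$, on which $\Phi_r(h)<0$ for some $h$ supported in that square.
\end{lemma}

\begin{proof}
Join links along a concentric square $G$ with side between $s/4$ and $s/2$, oriented counterclockwise. Let $G'$ be the concentric square of side $s/8$. By Chebyshev's inequality, the sum of the link variables minus $\xi(G\setminus G')$ is at most $C(1+\tau)s$ with probability at least $1/2$. The variable $\xi(G')$ is independent of this event, and exceeds $C(1+\tau)s$ with probability bounded below in terms of $\tau$. Apply \eqref{eq:concat}.
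\end{proof}

Straight arcs form an $(r,5r,0)$-link. Take $r=c_0(\log n)^{3/4}$ with $c_0$ small. The last two lemmas show that each square of side $n^{1/4}$ contains a function with $\Phi_r<0$ with probability bounded below. Together with (A3) and (A4), this gives
\begin{equation}\label{eq:LS}
\P\bigl(R_n\le c_0(\log n)^{3/4}\bigr)\to0,\qquad
\P\bigl(R_n>C_0(\log n)^{3/4}\bigr)\le Ce^{-c(\log n)^{3/2}} .
\end{equation}

\subsection{The mesoscopic input}

From now on $\Lambda$ is a sufficiently large parameter, to be thought of as $\log n$. Put
\[
\sigma=\Lambda^{-1/4},\qquad\theta=\Lambda^{-1/2},\qquad\lb=e^{\gamma\Lambda}.
\]
A sample size $n$ is \emph{admissible} if $\Lambda/2\le\log n\le2\Lambda$. A radius $r$ is \emph{admissible} if $c_0/2\le r\Lambda^{-3/4}\le2C_0$. For such radii,
\[
\sqrt\theta=\sigma\asymp r\theta^2\asymp r/\Lambda .
\]

Let $\varepsilon\le1/10$ be the absolute constant chosen in Appendix~\ref{app:reg}. Tile space by equal squares of side between $\lb^6$ and $2\lb^6$. Let $\mathcal L$ be the event that, in each square meeting the region under consideration,
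\begin{itemize}
\item the number of points divided by the area lies within $\lb^{-5}$ of one;
\item the points can be coupled to the uniform measure of the same mass on the square, at distance at most $\varepsilon c_0\Lambda^{3/4}/4$.
\end{itemize}
We fix $\gamma\le1/100$ so small that, by (A4), $\mathcal L$ fails with probability at most $\exp(-c\Lambda^{3/2})$ in any region of diameter at most $e^{4\Lambda}$.

\begin{lemma}\label{lem:meso}
Assume $\mathcal L$, and let $r$ or $2r$ be admissible. Let $x$, $y$ and the support of $u$ lie in a disc of radius $10\lb$, with $|u|\le\lb^2$.
\begin{enumerate}
\item[(i)] $\cost(x,y;u)\ge\frac12r|x-y|-Cr^2$. In particular, taking $x=y$, $\Phi_r(u)\ge-Cr^2$.
\item[(ii)] If $u$ vanishes outside the rectangle defining $T_w(x,y)$, and $|u|\le1$ within distance $2r$ of $x$ and $y$, then $\cost(x,y;u)\ge T_w(x,y)-Cr^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
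(i) Let $\pi$ be the coupling given by $\mathcal L$, with $w$ the atom and $z$ the continuous variable. Let $v$ be the left normal to $[x,y]$ of length $(1-\varepsilon)r$. Then $|w-(z-v)|\le r$. Replacing the continuous marginal by $\lambda$ costs at most $1$ in each integral below, so
\[
S_r(\vartheta_{xy}+du)\ge\int(\vartheta_{xy}+du)(z-v,w)\dd\pi-1
\ge\int\vartheta_{xy}(z-v,w)\dd\pi+\xi(u)-2 .
\]
Each segment from $z-v$ to $w$ moves to the left by at least $(1-2\varepsilon)r$. The last integral is therefore at least $\frac12r|x-y|-Cr^2$.

(ii) Let $H$ be the indicator of the half-plane to the left of $[x,y]$, with value $1/2$ on its boundary. Write $u=u_0+u_+-u_-$, where $u_+=(H+u-1)_+$ and $u_-=(H+u)_-$. Then $u_0$ competes in $T_w(x,y)$.

Let $B_r(z)$ be a disc containing neither endpoint. If it meets $[x,y]$, then $\vartheta_{xy}=dH$ on it, and $H+u_0$, $u_+$, $-u_-$ are nondecreasing functions of $H+u$. If it does not, then $\vartheta_{xy}=0$ on it and $H$ is constant on its intersection with the rectangle, so $u_0,u_+,-u_-$ are nondecreasing functions of $u$. In both cases the three suprema add. Hence
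\[
\cost(x,y;u)\ge\cost(x,y;u_0)+\Phi_r(u_+)+\Phi_r(-u_-)-Cr^2,
\]
and (i) applies.
\end{proof}

To reverse \eqref{eq:concat}, we need boundaries that do not come close to themselves.

\begin{definition}
A \emph{banded arc} is a pair $(P,u)$. Here $P$ is a simple oriented polygonal path whose edges have lengths in $[\Lambda/2,3\Lambda]$ and whose nonconsecutive edges are at distance at least $\Lambda/2$. The function $u$ satisfies $|u|\le1$ and is supported within distance $\Lambda/10$ of $P$. The cost $\cost(P,u)$ is that of the arc $h_P+u$ between the endpoints of $P$.

A \emph{banded system} is defined in the same way, with $P$ a null-homologous union of closed polygons on the torus. Its cost is $\Phi_r(h_P+u)$.
\end{definition}

Cut a banded arc or system at some vertices into banded arcs $(P_i,u_i)$, $1\le i\le q$, dividing $u$ according to the nearest edge. On the torus, we cut each component at two or more vertices, into pieces of diameter at most $L/10$. Let $\Gamma$ be the polygon formed by the chords of the pieces. Then
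\begin{equation}\label{eq:split}
\cost(P,u)\ge\sum_i\cost(P_i,u_i)-\xi(h_\Gamma)-Cq\Lambda^2 .
\end{equation}
Indeed, the noise terms add exactly. If $z$ is at distance more than $10\Lambda$ from the cut points, then $B_r(z)$ meets the band of at most one piece, so the integrands of $S_r$ add as well. Near the cut points they are bounded.

\begin{proposition}\label{prop:structure}
Let $n$ and $r$ be admissible. On $\mathcal L\cap\{R_n>r\}$ there is a banded system $(P,u)$, with vertices in $(L/\lceil L\rceil)\Z^2$, such that $h=h_P+u$ satisfies $\Phi_r(h)<0$ and:
\begin{enumerate}
\item[(i)] every component of $P$, lifted to the plane, has diameter at least $\lb$;
\item[(ii)] the length of $P$ in any disc of radius $\rho\in[\Lambda,\lb]$ is at most $C\rho$;
\item[(iii)] $\Phi_{r_2}(h)-\Phi_{r_1}(h)\asymp(r_2-r_1)|P|$ for $r/2\le r_1<r_2\le2r$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:reg}.

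\section{The critical length}\label{sec:critical}

\begin{proposition}\label{prop:critical}
For every admissible $r$ there is a deterministic length $\ell_c=\ell_c(r,\Lambda)$ such that, for every admissible $n$:
\begin{enumerate}
\item[(a)] $\P(R_n>r)\le C\exp\bigl(-c(\log_+(\ell_c/L))^{3/2}\bigr)+e^{-\Lambda}$;
\item[(b)] $\P(R_n\le r)\le C\exp\bigl(-c(L/\ell_c)^2\bigr)$;
\item[(c)] $\P(R_n>r)\ge p(K)>0$ whenever $\ell_c\le KL$ and $\Lambda$ is large in terms of $K$.
\end{enumerate}
\end{proposition}

Part (a) requires a lower bound on the cost of arcs with free endpoints. Parts (b) and (c) require cheap arcs with prescribed endpoints. The main task is to pass from one to the other.

\subsection{The free tension}

Call a banded arc \emph{diametral} if its endpoints realize the diameter of $P$. Such a path crosses the strip bounded by the perpendiculars to its chord at its endpoints, so $|h_P|\le1$. For the Poisson process and dyadic $d\ge\Lambda^3$, define
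\[
Z_d=\inf\frac{\cost(P,u)}{\diam P},\qquad f_d=\E Z_d ,
\]
where the infimum is over diametral arcs starting in $B_d(0)$ with $d\le\diam P<2d$.

Adding a point changes $Z_d$ by at most $2/d$, and only points in $B_{4d}(0)$ matter. By (A1), $Z_d$ is concentrated around $f_d$ at scale one. By Lemma~\ref{lem:meso}(i),
\begin{equation}\label{eq:base}
f_d\ge r/3\qquad(\Lambda^3\le d\le\lb).
\end{equation}
The complement of $\mathcal L$ contributes negligibly here, because $S_r\ge0$.

Let $D\in[\Lambda^3,e^{3\Lambda}]$ be dyadic and let $1\le t\le\Lambda$. Consider either a disc of radius $10D$ in the plane, or an admissible torus with $1000D\le L<2000D$. Put
\[
w_d=A\sqrt{t+\log(D/d)} .
\]
Let $\mathcal G(D,t)$ be the event that $\mathcal L$ holds and that, in this region and for every dyadic $d\in[\Lambda^3,D]$:
\begin{itemize}
\item every diametral arc with $d\le\diam P<2d$ costs at least $(f_d-w_d)\diam P$;
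\item every triangle $\Delta$ of diameter at most $50d$ has $|\xi(\Delta)|\le w_d\,d$.
\end{itemize}
By (A1)--(A3) and a union bound, this event has probability at least $1-e^{-t}$ for a suitable absolute $A\ge1$.

\begin{lemma}\label{lem:allarcs}
Assume $\mathcal G(D,t)$, and suppose that $f_d\ge5w_d$ for all dyadic $d\in[\Lambda^3,D']$, where $D'\le D$ is dyadic. Then every banded arc in the region with diameter less than $2D'$ costs at least $-Cr^2$. If its diameter lies in $[d,2d)$ with $d\ge\Lambda^3$ dyadic, it costs at least $(f_d-4w_d)\diam P$.
\end{lemma}

\begin{proof}
Arcs of diameter less than $\Lambda^3$ are covered by Lemma~\ref{lem:meso}(i). For the others, use induction on the number of edges. Cut at two vertices that realize the diameter. The middle piece is diametral, and the outer pieces are empty or have fewer edges. The function $h_\Gamma$ in \eqref{eq:split} is a signed sum of two triangles. The cost is thus at least $(f_d-w_d)\diam P-2w_dd-C\Lambda^2$, and $C\Lambda^2\le d$.
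\end{proof}

Let $\psi(y)=A_1+c_1y^{3/4}$. The constant $c_1$ will be small and $A_1$ will then be large. The constants in Lemmas~\ref{lem:down} and~\ref{lem:pin} do not depend on this choice.

Define $\ell_c$ as the least dyadic $D$ such that
\begin{equation}\label{eq:lc}
f_d<\psi(\log(D/d))\quad\text{for some dyadic }d\in[\Lambda^3,D].
\end{equation}
If there is no such $D\le e^{3\Lambda}$, let $\ell_c$ be the largest dyadic number not exceeding $e^{3\Lambda}$, and say that $\ell_c$ is \emph{capped}. In either case,
\begin{equation}\label{eq:above}
f_d\ge\psi\bigl(\log(\ell_c/2d)\bigr)\qquad(\Lambda^3\le d\le\ell_c/2).
\end{equation}
If $\ell_c$ is not capped, let $d_*$ be a scale for which \eqref{eq:lc} holds with $D=\ell_c$. By \eqref{eq:base}, $d_*>\lb$ when $c_1$ is small.

\begin{lemma}\label{lem:down}
If $d$ is dyadic and $16\Lambda^3\le d\le\ell_c$, then $f_{d/16}\le2f_d^++C$.
\end{lemma}

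\begin{proof}
Work on $\mathcal G(d,1)$ and put $d'=d/16$. By \eqref{eq:above}, Lemma~\ref{lem:allarcs} applies with $D'=d'$. Take an arc competing in $Z_d$, and cut it each time the current piece reaches diameter $d'$. This gives $q$ complete pieces and one remainder, with $qd'\ge0.9\diam P$.

The function $h_\Gamma$ is a signed sum of at most $q$ triangles of diameter at most $2d$. By \eqref{eq:split}, the cost is at least $qd'(f_{d'}-C)$. If $f_{d'}\ge C$, it follows that $Z_d\ge0.9(f_{d'}-C)$ with probability more than $1/2$. The concentration of $Z_d$ finishes the proof.
\end{proof}

\subsection{Pinning the endpoints}

\begin{lemma}\label{lem:pin}
If $d_0$ is dyadic and $\lb^{1/2}\le d_0\le\ell_c$, there is a link of length $Cd_0$, with tension $C(1+f_{d_0}^+)$ and $v=1$.
\end{lemma}

\begin{proof}
Let $d_i=16^{-i}d_0$, for those $i\ge0$ with $d_i\ge\Lambda^3$. By Lemma~\ref{lem:down}, $f_{d_i}^+\le2^i(f_{d_0}^++C)$.

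Tile the plane by squares of side $d_i/200$. Split the infimum defining $Z_{d_i}$ according to the two squares containing the endpoints. This produces a bounded number of variables, each concentrated at scale one. One of them therefore has mean at most $f_{d_i}+C$. Let $\rho_i\in[0.9d_i,2.1d_i]$ be the distance between the centers of its two squares.

By invariance under rigid motions, we can attach a copy of this variable to any two points at distance $\rho_i$. It controls the cost of an arc whose endpoints lie within $d_i/200$ of those points. For each pair of points of $(d_i/200)\Z^2\cap B_{20d_0}(0)$ at distance at most $1.5d_i$, fix a third point at distance $\rho_i$ from both, and attach copies to the two legs.

Let $\mathbf t$ be the least positive integer such that, for every $i$, all these copies are at most $f_{d_i}+C(\mathbf t+i)$, and all triangles in $B_{30d_0}(0)$ of diameter at most $10d_i$ have $|\xi|\le C(\mathbf t+i)d_i$. By (A1), (A2) and a union bound, $\P(\mathbf t>t)\le e^{-t}$ for integers $t\ge1$.

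Two points at distance at most $d_i$ can now be joined by two of these arcs and three gaps of length at most $d_{i+1}$, all within $5d_i$ of the first point. Start with $0$ and $(d_0,0)$. Fill the gaps recursively, and use straight arcs after the last scale. There are at most $3d_0^{0.4}$ final gaps. By \eqref{eq:concat}, the resulting arc costs at most
\[
C\sum_i3^id_i\,(f_{d_i}^++\mathbf t+i)+Cd_0^{0.4}r\Lambda^3\le Cd_0(1+f_{d_0}^++\mathbf t).
\]
This bound depends only on the points in $B_{30d_0}(0)$ and has variance $O(d_0^2)$. Joining a bounded number of copies in a line gives the link.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:critical}}

\emph{Part (a).} Choose a dyadic $D$ with $1000D\le L<2000D$. We may assume that $y=\log(\ell_c/2D)\ge0$. Take $t=\min\{\Lambda,\max(1,c_2y^{3/2})\}$. Given a large constant $C'$, we can choose $c_2$ small and $A_1$ large so that \eqref{eq:above} gives $f_d\ge C'w_d$ for all $d\le D$. We show that $R_n\le r$ on $\mathcal G(D,t)$.

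Otherwise, take the system of Proposition~\ref{prop:structure}. In each component, make one edge a piece of its own. Cut the rest each time the current piece reaches diameter $D$, leaving one remainder.

A component with no complete piece contributes nothing to $h_\Gamma$. Its remainder has diameter at least $\lb/2$, so by Lemma~\ref{lem:allarcs} it costs at least $\lb/2$. This exceeds the error terms for that component.

Let $q$ be the total number of complete pieces. Each costs at least $(f_D-4w_D)D$, and the components containing them give at most $3q$ edges of $\Gamma$. Replace each of these edges by a path of bounded length in the grid of mesh $L/1000$. This changes $h_\Gamma$ by $O(q)$ triangles of diameter $O(D)$, all covered by $\mathcal G(D,t)$. The new winding function is constant on the grid squares and has oscillation $O(q)$. Since $\xi(1)=0$, we get $|\xi(h_\Gamma)|\le Cqw_DD$.

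For $C'$ large, \eqref{eq:split} now shows that the system has positive cost, a contradiction.

\medskip
\emph{Parts (b) and (c).} If $\ell_c$ is capped, (b) is trivial and (c) is vacuous. Otherwise we claim that, for fixed $K$ and every $s\ge\ell_c/K$,
\begin{equation}\label{eq:claim}
\text{there is a link of length at most $s$, with $v=1$ and tension at most $C(K)$.}
\end{equation}
Put $a=\log(\ell_c/d_*)$. Lemma~\ref{lem:pin} gives a link of length $Cd_*$ and tension $\tau\le C(1+A_1+c_1a^{3/4})$. If $c_1$ is small enough, the length $\ell^+$ of Lemma~\ref{lem:iterate} satisfies $\ell^+\le C(A_1)\,d_*e^a=C(A_1)\,\ell_c$. That lemma proves \eqref{eq:claim} when $s\ge C(1+\tau)d_*$.

If $s<C(1+\tau)d_*$, then $e^a\le CK(1+a)$. Hence $a$ and $f_{d_*}$ are at most $C(K)$, while $d_*\le Ks$. Apply Lemma~\ref{lem:down} a number of times bounded in terms of $K$, and then Lemma~\ref{lem:pin} at a scale below $s/C$. This proves \eqref{eq:claim}.

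By \eqref{eq:claim} and Lemma~\ref{lem:loop}, a square of side $100\ell_c$ contains a function with $\Phi_r<0$ with Poisson probability at least some $p>0$. When $L/\ell_c$ is large, half of the torus contains $c(L/\ell_c)^2$ disjoint such squares. Independence and (A3) give (b). For (c), use $s=L/200$, one square of side $L/2$, and (A3). \qed

\section{Changing the sample size}\label{sec:compare}

\begin{proposition}\label{prop:compare}
There are absolute constants $c_*,C_*>0$ with the following property. Fix $K_0\ge1$ and let $\Lambda$ be large in terms of $K_0$. Let $n,n'$ be admissible, with $K=(n'/n)^{1/2}\in[1/2,K_0]$. If $r$ and
\[
r'=r+(c_*\log K-C_*)\sigma
\]
are admissible, then $\P(R_{n'}>r')\ge\P(R_n>r)-e^{-\Lambda}$.
\end{proposition}

In the next two subsections, costs are computed at one fixed admissible radius.

\subsection{The tension in thin rectangles}

For the Poisson process, define
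\[
t_j=2^{-j}\,\E T_{\theta2^j}\bigl(0,(2^j,0)\bigr),\qquad j\in J_0=\{j:\lb^{1/8}\le2^j\le\lb^{1/2}\}.
\]
Collinear concatenation shows that $t_j$ is nonincreasing. Lemma~\ref{lem:meso}(i) and the straight arc show that $0\le t_j\le2r$.

\begin{lemma}\label{lem:gain}
There is an absolute integer $M$ such that $t_{j+M}\le t_j-c\sigma$ whenever $j,j+M\in J_0$.
\end{lemma}

\begin{proof}
By (A1), the variables $T_{\theta2^j}$ form a $(2^j,t_j,C\theta)$-link. Apply Lemma~\ref{lem:routes} with $\varphi=a\theta$ and $m=2^{M-2}$. Append a straight arc, of relative length $O(\varphi^2)$, to reach total length $2^{j+M}$. The mean cost per unit length is at most
\[
t_j+Ca^2r\theta^2-c\sqrt{a\theta}+C\sqrt{\theta/m}+o(\sigma).
\]
This is at most $t_j-c'\sigma$ if $a$ is small and then $m$ is large.

The routes begin and end along the chord, and the resulting arcs lie in the rectangle of half-width $\theta2^{j+M}$. Lemma~\ref{lem:meso}(ii) therefore bounds $T_{\theta2^{j+M}}$ by their cost plus $Cr^2$ on $\mathcal L$. The complement of $\mathcal L$ is negligible by the Cauchy--Schwarz inequality.
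\end{proof}

Let $J=\{j:\lb^{1/4}\le2^j\le\lb^{1/3}\}$. This set has $\asymp\Lambda$ elements, and the total decrease of $t_j$ is at most $2r\lesssim\sigma\Lambda$. By Markov's inequality, for a suitable absolute $C$, at least $99\%$ of the indices $j\in J$ satisfy
\[
\sum_{i:\ i,i+1\in J_0}2^{-|i-j|/2}(t_i-t_{i+1})\le C\sigma .
\]
Call such an index \emph{good}. For good $j$,
\begin{equation}\label{eq:good}
|t_i-t_j|\le C\sigma2^{|i-j|/2}\qquad(i\in J_0).
\end{equation}
Put $\ell=2^j$, and let $\Lambda^{-3}\ell\le s=|x-y|\lesssim\ell$. Divide $[x,y]$ according to the binary expansion of $s$, and use a straight arc for the digits below $\lb^{1/8}$. Then \eqref{eq:good} gives
\begin{equation}\label{eq:mean}
\E T_{\theta s}(x,y)\le t_js+C\sigma\sqrt{s\ell}.
\end{equation}

\subsection{Uniform bounds over endpoints and positions}

Fix a good $j$ and let $\ell=2^j$. A \emph{box} with parameter $k$, where $1\le k\lesssim1/\theta$, is a set that equals $[0,100\ell]\times[-k\theta\ell,k\theta\ell]$ in some positively oriented orthonormal frame.

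\begin{lemma}\label{lem:box}
For each box $\mathcal B$ there is a variable $F_{\mathcal B}\ge0$, depending only on the Poisson points within distance $C\ell$ of $\mathcal B$, with $\E e^{F_{\mathcal B}/2}\le C$ and the following property. Suppose $x,y\in\mathcal B$ and the first coordinate of $y-x$ is at least $10\ell$. Then:
\begin{enumerate}
\item[(i)] some arc from $x$ to $y$, supported within $C\ell$ of $\mathcal B$, costs at most $t_j|x-y|+C\sigma\ell(k^2+F_{\mathcal B})$;
\item[(ii)] on $\mathcal L$, every arc from $x$ to $y$ supported in $\mathcal B$ with $|u|\le\ell^2$ costs at least $t_j|x-y|-C\sigma\ell(k^2+F_{\mathcal B})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) for the longer box $[-78\ell,178\ell]\times[-k\theta\ell,k\theta\ell]$. For $x=(p,q)$ and $0\le a\le a_0=\lceil2\log_2\Lambda\rceil$, set
\[
x_a=2^{-a}\bigl(\ell(\lfloor2^ap/\ell\rfloor+4),\ \theta\ell\lfloor2^aq/(\theta\ell)\rfloor\bigr).
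\]
Define $y_a$ from $y$ in the same way, with $-3$ in place of $+4$. Consider the path
\[
x,\ x_{a_0},\dots,x_1,\ x_0,\ y_0,\ y_1,\dots,y_{a_0},\ y .
\]
Use straight arcs for the first and last edges. These cost $O(r\ell\Lambda^{-2})=o(\sigma\ell)$. On every other edge, of length $s$ say, use a near-minimizer for $T_{\theta s}$.

An edge between levels $a$ and $a+1$ has length $\asymp2^{-a}\ell$ and slope $O(\theta)$. The middle edge has slope $O(k\theta)$. The total length thus exceeds the first coordinate of $y-x$ by $O(k^2\theta^2\ell)$. After multiplication by $t_j$, this is $O(k^2\sigma\ell)$. The errors from \eqref{eq:mean} add up to $O(\sigma\ell)$.

There are $O(k4^a)$ possible edges at level $a$, and $O(k^2)$ possible middle edges. The region between the path and its chord is a signed sum of the quadrilateral $xx_0y_0y$ and the triangles $xx_{a+1}x_a$, $yy_{a+1}y_a$. A triangle at level $a$ lies in one of $O(k4^a)$ rectangles of area $O(4^{-a}\theta\ell^2)$.

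Let $t\ge1$. By (A1), (A2) and a union bound, the following hold except with probability $Ce^{-t}$. At each level $a$, the centered edge costs and the values of $|\xi|$ on the triangles are at most $C2^{-a}\sigma\ell(t+a+\log k)$. The centered cost of the middle edge, and $|\xi|$ on any triangle in the longer box, are at most $C\sigma\ell(k+t)$.

Put $x'=(-78\ell,0)$, $y'=(178\ell,0)$ and $w=Ck\theta\ell$. We add the requirement
\[
T_w(x',y')\ge\E T_w(x',y')-C\sigma\ell(k+t),
\]
which also fails with probability at most $e^{-t}$. Let $F_{\mathcal B}$ be the least integer $t\ge1$ for which all these bounds hold. Summing over $a$ and using \eqref{eq:concat} proves (i).

For (ii), extend the given arc by the arcs just constructed from $x'$ to $x$ and from $y$ to $y'$. The result lies in the rectangle defining $T_w(x',y')$. Near $x'$ and $y'$ its edges lie on the axis, so it is bounded by one there. By Lemma~\ref{lem:meso}(ii), it costs at least $T_w(x',y')-Cr^2$.

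Choose $i\ge j+8$ with $w\le\theta2^i\lesssim w$. Collinear concatenation and \eqref{eq:good} give
\[
\E T_w(x',y')\ge256\ell\,t_i\ge256\ell\,t_j-C\sqrt k\,\sigma\ell .
\]
Subtract the bounds from (i) for the two extensions, and the noise of the quadrilateral $x'xyy'$. Since $|x'-x|+|x-y|+|y-y'|\le256\ell+Ck^2\theta^2\ell$, this proves (ii).
\end{proof}

A \emph{track} at scale $\ell$ consists of points $y_0,\dots,y_q$ in the plane and positive integers $k_1,\dots,k_q\lesssim1/\theta$, with $q\ge\Lambda^2$, such that:
\begin{itemize}
\item $20\ell\le|y_i-y_{i-1}|\le45\ell$;
\item for $i<q$, the points $y_{i-1},y_i,y_{i+1}$ lie within $2k_i\theta\ell$ of a line;
\item after projection to the torus, each disc of radius $\ell$ contains at most $C$ of the points.
\end{itemize}
To the $i$th edge we associate a box $\mathcal B_i$ with parameter $Ck_i$. Its direction $e$ has as angle the multiple of $\theta$ nearest to the angle of the edge. Its origin is the point of $\ell\Z\times\theta\ell\Z$, in that frame, nearest to $y_{i-1}-50\ell e$. Tracks are translated by a period so that $y_0\in[0,L)^2$.

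\begin{lemma}\label{lem:track}
For an admissible sample on the torus, except with probability $e^{-3\Lambda}$, every track at every good scale satisfies $\sum_iF_{\mathcal B_i}\le C\sum_ik_i^2$.
\end{lemma}

\begin{proof}
First let $\nu$ be Poisson on the torus. Given the integers $k_i$, there are $e^{O(\Lambda)}$ choices for the first box. Each box leaves $O(k_i^2)$ choices for the next one, namely $O(k_i)$ directions and $O(k_i)$ origins for each direction.

For a fixed sequence of boxes, the last property of a track lets us split the variables $F_{\mathcal B_i}$ into a bounded number of independent families. H\"older's inequality gives $\E\exp(c\sum_iF_{\mathcal B_i})\le C^q$. The probability that the bound fails with constant $C'$ is thus at most
\[
e^{O(\Lambda)}\sum_{q\ge\Lambda^2}\Bigl(\sum_{k\ge1}Ck^2e^{-cC'k^2}\Bigr)^q\le e^{-\Lambda^2}
\]
for $C'$ large. Conditioning on the number of points costs a factor $C\sqrt n$.
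\end{proof}

\subsection{Proof of Proposition~\ref{prop:compare}}

Primes refer to the sample of size $n'$, on the torus of side $KL$. All costs, and the numbers $t_j$, are computed at radius $r'$.

\emph{Step 1: the coupling.} By (A5), we can couple both samples to the same Brownian bridge. Except with probability $e^{-3\Lambda}$, we then have
\[
|\xi(G)-K^{-1}\xi'(KG)|\le C\Lambda^2
\]
for every axis-parallel rectangle $G\subset[0,L]^2$.

Let $\ell=2^j$ with $j\in J$. Let $\Gamma$ be a null-homologous system with $q$ edges of length at most $21\ell$ and vertices in $(L/\lceil L\rceil)\Z^2$. Replace each edge by a staircase with $O(\sqrt\ell)$ steps that stays within distance $\sqrt\ell$ of it. Up to a constant, the winding function of the staircases is a signed sum of $O(q\sqrt\ell)$ rectangles.

The signed region between an edge and its staircase has area $O(\ell^{3/2})$. There are $e^{O(\Lambda)}$ possible edges. By Bernstein's inequality, except with probability $e^{-3\Lambda}$, the noise $\xi$ of each such region and the noise $K^{-1}\xi'$ of its dilate are $O(\ell^{3/4}\sqrt\Lambda)$. Consequently, for all such $\Gamma$,
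\begin{equation}\label{eq:coupling}
|\xi(h_\Gamma)-K^{-1}\xi'(h_{K\Gamma})|\le Cq\ell^{3/4}\Lambda^2\le\sigma q\ell .
\end{equation}
Assume from now on that \eqref{eq:coupling} holds, that $\mathcal L$ holds for the first sample, and that Lemma~\ref{lem:track} holds for both. Assume also that $R_n>r$, and take $(P,u)$ and $h$ from Proposition~\ref{prop:structure}. We show that $R_{n'}>r'$.

\emph{Step 2: choosing the scale.} Lift each component of $P$, traversed once, to a path in the plane. For $j\in J$ and $\ell=2^j$, cut the path each time it reaches a vertex at distance at least $20\ell$ from the previous cut. By Proposition~\ref{prop:structure}(i), each component gives at least $\Lambda^2$ complete pieces. It also gives at most one remainder.

By Proposition~\ref{prop:structure}(ii), each piece has length $O(\ell)$, and each disc of radius $\ell$ contains a bounded number of cut points. Let $\Gamma$ be the system of all chords. The total length $\mathsf L$ of the chords of the complete pieces satisfies $\mathsf L\asymp|P|$.

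Let $k_i$ be the least positive integer such that the $i$th complete piece and the following piece, if any, lie within $k_i\theta\ell$ of a line. If $Q$ is the dyadic square of side $64\ell$ containing the endpoint of the $i$th piece, then $k_i\le1+C\beta(Q)/\theta$, with $\beta$ as in (A6). Each square is used a bounded number of times. Since $\theta^{-2}=\Lambda$, Jones's theorem gives
\[
\sum_{j\in J}2^j\sum_ik_i^2\le C\Lambda|P| .
\]
So at least $99\%$ of the indices $j\in J$ satisfy
\begin{equation}\label{eq:jones}
\ell\sum_ik_i^2\le C|P| .
\end{equation}
We choose $j$ such that \eqref{eq:jones} holds and both $j$ and $j'=j+\lfloor\log_2K\rfloor$ are good elements of $J$.

\emph{Step 3: copying the boundary.} The endpoints of the complete pieces of each component form a track at scale $2^j$. Their dilates by $K$ form a track at scale $2^{j'}$. Each complete piece, viewed as an arc, is supported in its box and is bounded by $C\ell$. Each remainder costs at least $-Cr^2$ by Lemma~\ref{lem:meso}(i). Therefore \eqref{eq:split}, Lemma~\ref{lem:box}(ii), Lemma~\ref{lem:track} and \eqref{eq:jones} give
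\[
\Phi_{r'}(h)\ge t_j\mathsf L-\xi(h_\Gamma)-C\sigma|P| .
\]
On the second torus, join the vertices of $K\Gamma$ by the arcs of Lemma~\ref{lem:box}(i), and use straight arcs for the remainders. A straight arc costs $O(Kr\ell)$, which is $O(K\sigma)$ times the length of its component. By \eqref{eq:concat}, we obtain a function $h'$ with
\[
K^{-1}\Phi'_{r'}(h')\le t_{j'}\mathsf L-K^{-1}\xi'(h_{K\Gamma})+C\sigma|P| .
\]
Lemma~\ref{lem:gain} when $K\ge1$, and \eqref{eq:good} when $K<1$, give $t_{j'}-t_j\le(C-c\log K)\sigma$. Combining these estimates with \eqref{eq:coupling},
\[
K^{-1}\Phi'_{r'}(h')\le\Phi_{r'}(h)+(C-c\log K)\,\sigma|P| ,
\]
with constants that do not depend on $K$.

Write $r'-r=x\sigma$. By Proposition~\ref{prop:structure}(iii) and $\Phi_r(h)<0$, we have $\Phi_{r'}(h)<(Cx_+-cx_-)\sigma|P|$. With $x=c_*\log K-C_*$, where $c_*$ is small and $C_*$ is large, it follows that $\Phi'_{r'}(h')<0$. Hence $R_{n'}>r'$. \qed

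\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
Take $\Lambda=\log n$. By \eqref{eq:LS}, all radii within $\sigma(\log\Lambda)^2$ of $m_n$ are admissible. Applying Proposition~\ref{prop:compare} repeatedly with $K=1/2$ gives, for $i\le\log\Lambda$ and $|r-m_n|\le\sigma\log\Lambda$,
\begin{equation}\label{eq:iter}
\P(R_n>r-C_1i\sigma)\ge\P(R_{4^in}>r)-ie^{-\Lambda},
\end{equation}
where $C_1$ is absolute.

\emph{The right tail.} Let $x\le\log\Lambda$, let $r=m_n+x\sigma$, and suppose that $p=\P(R_n>r)>\Lambda^{-10}$. By Proposition~\ref{prop:critical}(a),
\[
\log_+(\ell_c/L)\le C(\log(C/p))^{2/3}.
\]
By part (b) of the same proposition, $\P(R_{4^in}>r)\ge3/4$ for some $i\le C(\log(C/p))^{2/3}$. Then \eqref{eq:iter} gives $\P(R_n>r-C_1i\sigma)>1/2$, so $x<C_1i$. This proves \eqref{eq:right} for $x\le\log\Lambda$. It also shows that $p\le\Lambda^{-10}$ at $x=\log\Lambda$, which covers all larger $x$.

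\emph{The left tail.} Let $r=m_n-\sigma$. Since $\P(R_n>r)\ge1/2$, Proposition~\ref{prop:critical}(a) gives $\ell_c(r,\Lambda)\le CL$. Part (b) and \eqref{eq:iter} give
\[
\P\bigl(R_n\le m_n-(1+C_1i)\sigma\bigr)\le C\exp(-c4^i)+ie^{-\Lambda}\qquad(i\le\log\Lambda).
\]
This implies \eqref{eq:left}, using monotonicity for large $x$.

\emph{Nondegeneracy.} Fix $x\ge0$ and keep $r=m_n-\sigma$. Choose $K\ge1$ with $c_*\log K-C_*\ge x+1$, and let $n_1=\lfloor n/K^2\rfloor$. Since $\ell_c\le CK\sqrt{n_1}$, Proposition~\ref{prop:critical}(c) gives $\P(R_{n_1}>r)\ge p(CK)$. Proposition~\ref{prop:compare}, applied from $n_1$ to $n$, gives
\[
\P(R_n>m_n+x\sigma)\ge p(CK)-e^{-\Lambda}.
\]
This proves \eqref{eq:nondeg}.

Every subsequential limit therefore has support unbounded above and inherits the two tail bounds. The bound on the left tail excludes Gaussian laws, and the two bounds together exclude Gumbel laws of either orientation.
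\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Integrate \eqref{eq:right} and \eqref{eq:left} over $0\le x\le C_0\log n$. Outside this range, use \eqref{eq:LS} and $0\le R_n\le\sqrt n$. This gives $\E Y_n^2\le C$. On the other hand, $\P(Y_n\le0)\ge1/2$, and $\P(Y_n>1)\ge c$ by \eqref{eq:nondeg}, so $\Var Y_n\ge c$. Finally, $\Var W_\infty(\mu_n,\mu)=n^{-1}(\log n)^{-1/2}\Var Y_n$.
\end{proof}

\appendix

\section{Standard inputs}\label{app:tools}

\begin{enumerate}
\item[(A1)] \emph{Poisson concentration} \cite{Wu00}. Suppose $F$ depends only on the Poisson points in a region of area $\mathcal A$, and adding a point changes $F$ by at most one. Then, for $t\ge1$,
\[
\P\bigl(|F-\E F|>C(\sqrt{\mathcal At}+t)\bigr)\le e^{-t}.
\]

\item[(A2)] \emph{Triangles.} Triangles form a Vapnik--Chervonenkis class. Hence the supremum of $|\xi|$ over the triangles in a rectangle of area $\mathcal A\ge1$ has mean $O(\sqrt{\mathcal A})$ \cite[Sections~2.6 and~2.14]{vdVW96}. By (A1), it exceeds $C(\sqrt{\mathcal At}+t)$ with probability at most $e^{-t}$.

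\item[(A3)] \emph{De-Poissonization.} The sample on $\T_L$ is the Poisson process conditioned on having $n$ points, an event of probability $\asymp n^{-1/2}$. On a region of area $\mathcal A\le n/2$ containing $k$ points, the density of its law with respect to the Poisson law is
\[
\frac{\P(\mathrm{Poi}(n-\mathcal A)=n-k)}{\P(\mathrm{Poi}(n)=n)} .
\]
By Stirling's formula, for large $n$ this is at most $2$, and at least $c(t)>0$ when $|k-\mathcal A|\le t\sqrt n$. Thus an event determined by such a region, with Poisson probability $p$, has probability between $c(p)$ and $2p$ for the sample.

\item[(A4)] \emph{The Leighton--Shor upper bound} \cite{LS89}, \cite[Section~4.7]{Tal21}. The empirical measure of $m$ independent uniform points in the unit square is within $W_\infty$-distance $C(\log m)^{3/4}/\sqrt m$ of the uniform measure, except with probability $C\exp(-c(\log m)^{3/2})$.

\item[(A5)] \emph{Tusn\'ady's approximation} \cite{Tus77,CLB98}. The uniform empirical process $\alpha_n$ on $[0,1]^2$ can be coupled with a Brownian bridge $B$ so that, for $x>0$,
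\[
\P\Bigl(\sqrt n\sup_G|\alpha_n(G)-B(G)|>C(x+\log n)\log n\Bigr)\le Ce^{-x},
\]
where $G$ ranges over axis-parallel rectangles.

\item[(A6)] \emph{Jones's theorem} \cite{Jon90}. For a planar curve $P$ and a dyadic square $Q$ of side $\ell(Q)$, let $\beta(Q)\ell(Q)$ be the width of the thinnest strip containing $P\cap3Q$. Then $\sum_Q\beta(Q)^2\ell(Q)\le C|P|$.
\end{enumerate}

\section{Regularity of extremal regions}\label{app:reg}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
Choose a set $S$ of atoms minimizing $\Phi_r(\1_S)$. Put $U=S^r$ and $\Sigma=\{x:B_r(x)\subset U\}$. Then $S\subset\Sigma$ and $\Sigma^r=U$. So $h_0=\1_\Sigma$ minimizes $\Phi_r$ among indicators and, by the layer-cake formula, among functions with values in $[0,1]$. Since $\Phi_r(h_0)<0$, neither $U$ nor its complement is empty.

Let $\mathcal C=U\setminus\Sigma^{\varepsilon r}$. Let $g$ be the continuous function that equals $1$ on $\Sigma^{\varepsilon r}$, vanishes off $U$, and is affine in the distance to $\Sigma$ on $\mathcal C$. Thus $|\nabla g|=\1_{\mathcal C}/((1-\varepsilon)r)$ almost everywhere.

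The set $U\setminus\Sigma$ lies within distance $r$ of $\partial U$. Each $z\in\partial U$ is at distance $r$ from $\Sigma$ and lies on a disc of radius $r$ contained in $U$. Hence
\begin{equation}\label{eq:collar}
\lambda(\mathcal C\cap B_r(z))\ge cr^2\qquad(z\in\partial U).
\end{equation}

\emph{Step 1: a comparison inequality.} Let $\chi$ and $\phi$ be Lipschitz functions with values in $[0,1]$, with $\chi$ supported in a disc of radius $10\lb$. Put
\[
E(z)=\sup_{B_r(z)}|\nabla\chi|\cdot\sup_{B_r(z)}|\phi-h_0| .
\]
The competitor $h_1=h_0+\chi(\phi-h_0)$ satisfies
\[
\sup_{B_r(z)}h_1\le\1_U(z)+\chi(z)\Bigl(\sup_{B_r(z)}\phi-\1_U(z)\Bigr)+rE(z).
\]
The coupling in $\mathcal L$ gives
\[
\int\chi(h_0-\phi)\dd\nu\le\int\Bigl[\chi(z)\Bigl(\1_{\Sigma^{\varepsilon r}}(z)-\inf_{B_{\varepsilon r}(z)}\phi\Bigr)+rE(z)\Bigr]\dd z+1 .
\]
Since $\Phi_r(h_1)\ge\Phi_r(h_0)$, we obtain
\begin{equation}\label{eq:quasi}
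\int_{\mathcal C}\chi\le\int\chi(z)\Bigl(\sup_{B_r(z)}\phi-\inf_{B_{\varepsilon r}(z)}\phi\Bigr)\dd z+2r\int E+1 .
\end{equation}

\emph{Step 2: density estimates.} Taking $\phi=0$ and a standard cutoff in \eqref{eq:quasi} gives
\begin{equation}\label{eq:upper}
\lambda(\mathcal C\cap B_\rho)\le Cr\rho\qquad(r\le\rho\le2\lb)
\end{equation}
for every disc $B_\rho$. By \eqref{eq:collar}, the part of $\partial U$ in $B_\rho$ is covered by $O(\rho/r)$ discs of radius $r$.

Next fix $z\in\partial U$ and let $V(\rho)=\lambda(U\cap B_\rho(z))$. Take $\phi=0$, and let $\chi$ decrease from $1$ to $0$ between the radii $\rho$ and $\rho+r$. The Sobolev inequality and \eqref{eq:quasi} give
\[
\|\chi g\|_2\lesssim\int|\nabla(\chi g)|\lesssim\frac{V(\rho+3r)-V(\rho-3r)+1}{r}.
\]
Every point of $U$ is within distance $r$ of the center of a disc of radius $r/2$ on which $g\ge1/2$. So $\|\chi g\|_2^2\gtrsim V(\rho-3r)$. Starting from $V(r)\gtrsim r^2$, this difference inequality yields $V(\rho)\gtrsim\rho^2$.

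The same argument applies with $\phi=1$, with $1-g$ in place of $g$, and with $(\Sigma^c)^r$ in place of $U$. Here we use that $1-g\ge1/3$ within distance $r/2$ of $U^c$. We conclude that
\begin{equation}\label{eq:lower}
\int_{B_\rho(z)}g^2\gtrsim\rho^2,\qquad\int_{B_\rho(z)}(1-g)^2\gtrsim\rho^2\qquad(z\in\partial U,\ Cr\le\rho\le\lb).
\end{equation}
The constants so far do not depend on $\varepsilon\le1/10$.

\emph{Step 3: flatness at scale $\Lambda$.} We claim that the following holds if $\varepsilon$ is a small enough absolute constant and $\Lambda$ is large. For every $z\in\partial U$ there is a half-plane $H$ with $z\in\partial H$ such that, in $B_{100\Lambda}(z)$, the sets $U$ and $H$ agree at distance more than $10^{-3}\Lambda$ from $\partial H$.

Suppose not, and take counterexamples with $\varepsilon\to0$, $\Lambda\to\infty$ and $\lb/\Lambda\to\infty$. Center them at $z$ and rescale by $\Lambda$. By \eqref{eq:upper}, the functions $g$ have locally bounded variation, and the $2r$-neighborhood of $\partial U$ has locally vanishing area. Along a subsequence, $g$ and $h_0$ therefore converge in $L^1_{\mathrm{loc}}$ to an indicator $\1_G$.

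Divide \eqref{eq:quasi} by $r\Lambda$ and pass to the limit. For smooth $\chi$ and $\phi$ we get
\[
\int\chi\dd|D\1_G|\le\int\chi|\nabla\phi|+2\int|\nabla\chi|\,|\phi-\1_G| .
\]
Let $G'$ be a compact perturbation of $G$, choose $\chi=1$ near $G\triangle G'$, and let $\phi$ approximate $\1_{G'}$. This shows that $G$ minimizes perimeter in the whole plane. By \eqref{eq:lower}, the origin lies on its boundary. Hence $G$ is a half-plane \cite[Chapter~28]{Mag12}.

By \eqref{eq:lower} again, the points of $\partial U$ in any bounded set approach $\partial G$. Together with the $L^1$ convergence, this contradicts the choice of the counterexamples.

\emph{Step 4: the polygon.} Choose a maximal $\Lambda$-separated subset of $\partial U$, and move each of its points to the nearest point of $(L/\lceil L\rceil)\Z^2$. By Step~3, near any of these points all the others lie in order along an almost straight line, with consecutive distances between $0.9\Lambda$ and $2.1\Lambda$. Join consecutive points, keeping $U$ on the left.

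This gives disjoint simple closed polygons $P$, whose nonconsecutive edges are at distance at least $\Lambda/2$. The region to their left agrees with $\Sigma$ at distance more than $\Lambda/10$ from $P$. Thus $\1_\Sigma=h_P+u$ is a banded system.

Let $r/2\le r_1<r_2\le2r$. In the disc of radius $\Lambda/3$ about a vertex, there is a family of parallel segments, of total width $c\Lambda$, each running from $\Sigma$ to the complement of $\Sigma^{2r}$. Since the distance to $\Sigma$ is $1$-Lipschitz, the set $\Sigma^{r_2}\setminus\Sigma^{r_1}$ has area at least $c(r_2-r_1)\Lambda$ in this disc. Taking $r_1=r/2$ and $r_2=r$ and using \eqref{eq:upper} proves (ii).

Conversely, by Step~2, the part of $\Sigma^{r_2}\setminus\Sigma^{r_1}$ near one edge is covered by $O(\Lambda/r)$ discs of radius $r$. In each of them its area is $O(r(r_2-r_1))$. This follows from Kneser's inequality \cite{Kne51}, $\lambda(A^{r_2})\le(r_2/r_1)^2\lambda(A^{r_1})$, applied to the part $A$ of $\Sigma$ within distance $2r$ of the disc. This proves (iii), separately for each component of $P$.

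Finally, consider a component whose lift has diameter less than $\lb$. It is contractible. With its part of $u$, it defines a function $h_2$ supported in a disc of radius $2\lb$. The bands of different components are more than $4r$ apart, so $\Phi_r(\1_\Sigma)=\Phi_r(\1_\Sigma-h_2)+\Phi_r(h_2)$. By (iii) and Lemma~\ref{lem:meso}(i),
\[
\Phi_r(h_2)\ge\Phi_{r/2}(h_2)+cr\Lambda\ge cr\Lambda-Cr^2>0 .
\]
We may therefore discard all such components. The remaining system has negative cost and satisfies (i)--(iii).
\end{proof}

\end{document}
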